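\documentclass{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{enumerate}
\usepackage{url}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}
\numberwithin{table}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CCC}{\mathcal C}
\newcommand{\VVV}{\mathcal V}
\newcommand{\dual}{^{\vee}}
\newcommand{\intf}[1]{\langle #1\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{A dense even lattice of rank $38$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct an even lattice of rank $38$, minimum $6$ and determinant $15552$
from a Reed--Solomon code of length $7$ over $\F_9$.
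It is $15/8$ times as dense as the best published packing in this dimension,
and its kissing number is $720672$.
With its sections and one extension, it improves the published packing records in dimensions $35$ to $39$
and the kissing records in dimensions $37$ and $38$.
\end{abstract}
\maketitle

\section{Introduction}
By a \emph{lattice} we mean a discrete subgroup $L$ of a Euclidean space.
We write $\intf{v,v'}$ for the inner product, and put $v^2:=\intf{v,v}$ and $Q(v):=v^2/2$.
The lattice is \emph{even} if $Q(L)\subset\Z$.
Its determinant and its dual are denoted by $\det(L)$ and $L\dual$.
The least value of $v^2$ on $L\setminus\{0\}$ is the \emph{minimum} $\min(L)$,
and the number of vectors attaining it is the \emph{kissing number} $\tau(L)$.
When $L$ has rank $n$, its sphere packing has \emph{center density}
$$
\delta(L):=\frac{(\min(L)/4)^{n/2}}{\sqrt{\det(L)}}.
$$

Dense packings are a principal reason for studying extremal even unimodular lattices,
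and a standard way to find both is to glue small lattices along a code.
Shimada~\cite{Shi} obtained an extremal lattice of rank $64$ from $32$ copies of a binary lattice
and a generalized quadratic residue code.
The proof that its minimum is $6$ required about $75$ days of computation.
Earlier, Quebbemann~\cite{Que84, Que87} had reached minimum $6$
by gluing eight scaled copies of $E_8$, or of $D_4$, along codes in characteristic $3$;
see also~\cite[Chapter 8]{CS}.
His lattice made from $D_4$ still holds the packing record in dimension $32$.
Between dimensions $32$ and $48$, the records are tabulated in~\cite{Cohn, NS, Zub}.
They include the code construction of Kschischang and Pasupathy~\cite{KP} in dimension $36$.
In dimensions $38$ to $42$ they are held by the cross-sections of an extremal lattice of rank $48$
recently found by Dorofeev, Sun and Wang~\cite{DSW}.

We show that such cross-sections can be beaten by a wide margin.

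\begin{theorem}\label{thm:main}
There is an even lattice $L_{38}$ of rank $38$ with
$$
\min(L_{38})=6,\qquad \det(L_{38})=2^6\cdot 3^5,\qquad \tau(L_{38})=720672.
$$
\end{theorem}

\begin{theorem}\label{thm:others}
For $n=35, 36, 37$ and $39$, there is an even lattice $L_n$ of rank $n$ and minimum $6$
with the determinant shown in Table~\ref{table:main}.
Moreover, $\tau(L_{37})=505640$.
\end{theorem}

\begin{table}[h]
$$
\begin{array}{c|c|r|rl}
n & \det(L_n) & \delta(L_n) & \multicolumn{2}{c}{\textrm{previous record}}\\
\hline
35 & 2^9\cdot 3^5 & 3.421 & 2.828 & \textrm{\cite{NS}}\\
36 & 2^6\cdot 3^6 & 6.842 & 4.439 & \textrm{\cite{KP}}\\
37 & 2^7\cdot 3^5 & 10.263 & 5.657 & \textrm{\cite{NS}}\\
38 & 2^6\cdot 3^5 & 17.776 & 9.481 & \textrm{\cite{DSW}}\\
39 & 2^8\cdot 3^4 & 18.855 & 18.359 & \textrm{\cite{DSW}}
\end{array}
$$
\caption{Center densities, rounded to three decimals}\label{table:main}
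\end{table}

The last column gives the best published packings known to us, lattice or not.
The gain is greatest in ranks $37$ and $38$, where the factors are about $1.81$ and exactly $15/8$.
In these two ranks we also obtain the following:

\begin{corollary}
The kissing number of Euclidean space is at least $505640$ in dimension $37$,
and at least $720672$ in dimension $38$.
\end{corollary}

The best earlier bounds that we know are due to Lin~\cite{Lin} and come from non-lattice configurations.
They are $499816$ in dimension $37$,
from the construction of Edel, Rains and Sloane~\cite{ERS} with a constant weight code of size $2860$,
and $591612+2\cdot 6855=605322$ in dimension $38$.
Our lattices are not unimodular, and we do not claim that they are optimal.

The general scheme, a Reed--Solomon code on one half of the coordinates modulo $3$
and its dual on the other half, is Quebbemann's.
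His argument needs a code of minimum distance $7$, and hence eight summands.
We use a code of length $7$ and minimum distance $6$ on the root lattice $D_4^3\oplus E_6^4$,
and attach one copy of $A_2$.
The words of weight $6$ now threaten to give vectors of square-norm $4$.
The new point is that the roots of $E_6$ satisfy a non-linear equation modulo $3$.
We store the missing eighth symbol of the code in the spare coordinates of the four copies of $E_6$,
in such a way that this equation rules out all those vectors.
No machine computation is used.

Section~\ref{sec:pre} describes the reductions of $D_4$, $A_2$ and $E_6$ modulo $3$.
Section~\ref{sec:38} defines $L_{38}$ and determines its minimum,
and Section~\ref{sec:short} counts its minimal vectors.
Theorem~\ref{thm:others} is proved in Section~\ref{sec:others}.

\medskip
{\bf Conventions.}
We write $\F_9=\F_3(i)$ with $i^2=-1$.
For $x=a+bi$ with $a,b\in\F_3$, we put $\re x:=a$, $\im x:=b$, $\bar x:=a-bi$ and $\nu(x):=x\bar x$.
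If $x\ne0$, then $\nu(x)=\pm1$ and $1/x=\nu(x)\bar x$.
A \emph{root} is a vector with $Q=1$.
All congruences are modulo $3$.

\section{Preliminaries}\label{sec:pre}
\subsection{Lattices from codes modulo $3$}\label{subsec:code}
Let $N$ be an even lattice of rank $n$ containing a root,
and let $\CCC$ be a subspace of $N/3N$ on which $Q\equiv 0$.
Let $M\subset N$ be the inverse image of $\CCC$.
Dividing the inner product of $M$ by $3$, we get an even lattice $L(N,\CCC)$ with
\begin{equation}\label{eq:det}
\det L(N,\CCC)=3^{\,n-2\dim\CCC}\det(N).
\end{equation}
In this situation, $Q$ and $\intf{\ ,\ }$ will always refer to the original inner product of $N$.
Since $3N\subset M$, the minimum of $L(N,\CCC)$ is $6$
precisely when $M$ has no vector with $Q=3$ or $Q=6$.
The minimal vectors are then those with $Q=9$.

\subsection{Three root lattices modulo $3$}\label{subsec:roots}
We use the following standard facts~\cite[Chapter 4]{CS}.
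The numbers of vectors with $Q=1,2,3,4$ are $24, 24, 96, 24$ in $D_4$,
and $72, 270, 720, 936$ in $E_6$.
The lattice $E_6$ is the only even lattice of rank $6$ and determinant $3$.
On each of the two non-zero classes of $E_6\dual/E_6$,
the form $Q$ takes values in $\frac23+\Z_{\ge0}$, and the value $\frac23$ is taken $27$ times.

\medskip
{\bf The lattice $D_4$.}
We regard $D_4$ as the ring of Hurwitz quaternions, with $Q$ the reduced norm.
Fix a ring isomorphism of $D_4/3D_4$ with the ring of $\F_3$-linear endomorphisms of $\F_9$.
It carries $Q$ to the determinant.
The \emph{coordinates} $(x,y)\in\F_9^2$ of a vector are the images of $1$ and $i$ under its endomorphism.
Thus
$$
Q\equiv\im(\bar x y).
$$
As $D_4\dual/D_4$ has order $4$, the coordinates extend to $D_4\dual$.
The $24$ vectors of square-norm $1$ in $D_4\dual$ are distinct modulo $3D_4\dual$,
so their coordinates are the $24$ pairs with $\im(\bar xy)=1/2=-1$.
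Each non-zero class of $D_4\dual/D_4$ contains eight of these vectors,
which form one orbit under left multiplication by the quaternion group of order $8$.
This group reduces to the unique Sylow $2$-subgroup of $\mathrm{SL}_2(\F_3)$,
which consists of the maps
$$
\xi\mapsto\lambda\xi\quad(\nu(\lambda)=1),\qquad\qquad \xi\mapsto\lambda\bar\xi\quad(\nu(\lambda)=-1).
$$
These maps preserve $\re(y/x)$, and $\re(y/x)$ takes each value on eight of the $24$ pairs.
We can therefore label the three classes as $\Delta_\varepsilon$ ($\varepsilon\in\F_3$)
so that $\re(y/x)=\varepsilon$ for the vectors of square-norm $1$ in $\Delta_\varepsilon$.

\medskip
{\bf The lattice $A_2$.}
This lattice is generated by three roots $a_\varepsilon$ ($\varepsilon\in\F_3$) with sum zero.
We define coordinates $(t,s)\in\F_3^2$ on $A_2/3A_2$ by $a_\varepsilon\mapsto(1,\varepsilon)$.
Then $Q\equiv t^2$.
The six roots have $t\neq 0$, and the six vectors with $Q=3$ have $t=0$ and $s\ne0$.

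\medskip
{\bf The lattice $E_6$.}
Let $A$ be $A_2$ with its inner product halved.
In $D_4\dual\oplus A$, the union of $D_4\oplus 2A$
and the three sets $\Delta_\varepsilon\times(a_\varepsilon+2A)$ is an even lattice
of determinant $4\cdot12/4^2=3$. We take it as our model of $E_6$.
We obtain coordinates $(x,y,t,s)\in\F_9^2\times\F_3^2$ on $E_6/3E_6$, and
\begin{equation}\label{eq:QE6}
Q\equiv\im(\bar xy)-t^2.
\end{equation}
The radical of this form is given by $x=y=t=0$,
so the vectors with $x=y=t=0$ are those of $3E_6\dual$.

\medskip
For a vector of $D_4$ we put $t=s=0$, so that~\eqref{eq:QE6} holds for $D_4$ too.

\begin{lemma}\label{lem:root}
Let $R$ be $D_4$ or $E_6$.
\begin{enumerate}[\rm (1)]
\item A class of $R/3R$ with $Q\equiv1$ has $x\ne0$. It contains a root if and only if
$$
s=t\,\re(y/x).
$$
\item Let $(x,y,t,s)$ be the coordinates of a root, and let $c\in\F_9^\times$ satisfy $\re(\bar cx)=t$. Then
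$$
s=\re(\bar cy)+\im(x/c).
$$
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Since $-t^2\ne1$, we have $x\neq0$.
The $24$ roots of $D_4$ give the $24$ pairs $(x,y)$ with $\im(\bar xy)=1$, and they have $t=s=0$.
The other $48$ roots of $E_6$ are the vectors $(d,\pm a_\varepsilon)$ with $d\in\Delta_\varepsilon$ and $d^2=1$.
For them, $(x,y)$ is any pair with $\im(\bar xy)=-1$, and $(t,s)=\pm(1,\re(y/x))$.

(2) Write $y/x=\varepsilon+i\eta$ with $\varepsilon,\eta\in\F_3$.
By~\eqref{eq:QE6} we have $\eta=\nu(x)(1+t^2)$, and by (1)
$$
\re(\bar cy)=\varepsilon t-\eta\im(\bar cx)=s-\eta\im(\bar cx).
$$
If $\im(\bar cx)\ne0$, then $\nu(c)\nu(x)=t^2+1$, so that $\eta=\nu(c)$.
Hence in all cases $\eta\im(\bar cx)=\nu(c)\im(\bar cx)=\im(x/c)$.
\end{proof}

The next lemma is needed mainly for the kissing numbers.

\begin{lemma}\label{lem:mult}
Let $R$ be $D_4$ or $E_6$, and consider a class of $R/3R$ with $(x,y,t)\ne(0,0,0)$.
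Its vectors with $Q\le4$ are as follows.
\begin{enumerate}[\rm (1)]
\item If $Q\equiv0$, there are three, all with $Q=3$.
\item If $Q\equiv2$, there is one, with $Q=2$.
\item If the class contains a root $r$, they are $r$ and $-2r$.
\item If $Q\equiv1$ and the class contains no root, there are six, all with $Q=4$.
\end{enumerate}
\end{lemma}

\begin{proof}
The numbers of classes of the four kinds are $32, 24, 24, 0$ for $D_4$, and $240, 270, 72, 144$ for $E_6$.
If $v\ne v'$ lie in one class, then $Q(v-v')$ is a positive multiple of $9$.
The triangle inequality now gives (3), and shows that a class has at most one vector with $Q=2$.
Two vectors with $Q=3$ in one class have inner product at most $-3$, so there are at most three of them.
Two vectors with $Q=4$ in one class have inner product $-1$.
Seven such vectors would have a positive definite Gram matrix, so there are at most six.
Comparing with the total numbers of vectors recalled above, we see that all these bounds are attained.
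\end{proof}

\section{A lattice $L_{38}$ of rank $38$}\label{sec:38}
We divide the set $P:=\F_9\setminus\{0,\,1+i\}$ into
$$
P_D:=\{-i,\;1-i,\;-1-i\},\qquad P_E:=\{1,\;-1,\;i,\;-1+i\}.
$$
The function $1+\im w$ vanishes on $P_D$, and takes the values $1,1,-1,-1$ on $P_E$.
Put $R_w:=D_4$ for $w\in P_D$ and $R_w:=E_6$ for $w\in P_E$, and
$$
N':=\bigoplus_{w\in P}R_w,\qquad N:=N'\oplus A_2 .
$$
For $v\in N$, the component $v_w\in R_w$ has coordinates $(x_w,y_w,t_w,s_w)$,
and the component $v_*\in A_2$ has coordinates $(t_*,s_*)$.
Sums over $w$ run through $P$ unless a range is indicated.

\begin{definition}
Let $\CCC\subset N/3N$ be the set of classes for which there exist $u,z\in\F_9$ such that
\begin{gather}
x_w=uw+z\quad(w\in P),\qquad t_w=(1+\im w)\re z+t_*\quad(w\in P_E),\tag{C1}\\
\sum_w y_w=i\re(z-u),\qquad \sum_w\bar w\,y_w=i\re z,\tag{C2}\\
s_*+\sum_w s_w=\im z.\tag{C3}
\end{gather}
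\end{definition}

The words $(x_w)$ form a Reed--Solomon code of length $7$.
The eighth symbol mentioned in the Introduction is $z$, the value at the omitted point $w=0$.

\begin{proposition}\label{prop:iso}
The set $\CCC$ is a subspace of dimension $19$, and $Q\equiv0$ on $\CCC$.
\end{proposition}

\begin{proof}
All conditions are linear over $\F_3$.
The coordinates $x$ and $t$ are parametrized by $(u,z,t_*)$, which gives dimension $5$.
The coordinates $y$ and $s$ range over a space of dimension $14+5$,
on which (C2) and (C3) impose five independent conditions.
Hence $\dim\CCC=19$.
By (C1) and (C2),
\begin{equation}\label{eq:iso}
\begin{aligned}
\im\sum_w\bar x_wy_w&=\re u\,\re z+\re z\,\re(z-u)=(\re z)^2,\\
\sum_wt_w^2&=(\re z)^2+t_*^2.
\end{aligned}
\end{equation}
Therefore $Q\equiv\im\sum\bar x_wy_w-\sum t_w^2+t_*^2=0$.
\end{proof}

Let $M\subset N$ be the inverse image of $\CCC$, and put
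$$
L_{38}:=L(N,\CCC).
$$
By~\eqref{eq:det}, we have $\det(L_{38})=\det(N)=4^3\cdot3^4\cdot3=2^6\cdot3^5$.
The following lemma is the heart of the construction.

\begin{lemma}\label{lem:key}
Let $u\ne0$, and suppose that $uj+z=0$ for some $j\in P$.
Let $v\in N'$ satisfy {\rm (C1)} and {\rm (C2)} with $t_*=0$.
Suppose that $v_j=0$ and that $v_w$ is a root for every $w\ne j$. Then
$$
G:=\sum_ws_w-\im z
$$
depends only on $(u,z)$, and is not zero.
\end{lemma}

\begin{proof}
Since $0\notin P$, we have $z\ne0$.
Suppose first that $\re z=0$.
Then every $t_w$ is zero, and so is every $s_w$ by Lemma~\ref{lem:root}(1).
Thus $G=-\im z\ne0$.

Now suppose that $\re z\ne0$. Replacing $v$ by $-v$ if necessary, we may assume that $\re z=1$.
Then $t_w=1+\im w$ for all $w\in P$. As $t_j=0$, we have $j\in P_D$.
Put $c:=i/\bar u$. Then
\begin{equation}\label{eq:cx}
\bar c\,x_w=-i(w-j),\qquad\textrm{so that}\qquad \re(\bar c\,x_w)=\im w+1=t_w.
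\end{equation}
Hence the formula of Lemma~\ref{lem:root}(2) holds for each $w\ne j$, and it holds trivially for $w=j$.
We add these seven equations. By (C2),
$$
\re\Big(\bar c\sum_wy_w\Big)=(1-\re u)\re(1/u)=\nu(u)(1-\re u)\re u .
$$
Since the elements of $P$ add up to $-1-i$, we have $\sum x_w=-u(1+i+j)$, and so
$\im(\sum x_w/c)=\nu(u)(1+\re j)$. Therefore
$$
G=\nu(u)\big((1-\re u)\re u+1+\re j\big)-\im z,\qquad\textrm{where}\quad u=-z/j.
$$
There are nine pairs $(j,z)$, and Table~\ref{table:G} shows that $G\ne0$ for each of them.
\end{proof}

\begin{table}[h]
$$
\begin{array}{c|ccc}
 & z=1 & z=1+i & z=1-i\\
\hline
j=-i & (-i,\;1) & (1-i,\;1) & (-1-i,\;-1)\\
j=1-i & (1+i,\;1) & (-i,\;1) & (-1,\;1)\\
j=-1-i & (-1+i,\;-1) & (1,\;-1) & (-i,\;1)
\end{array}
$$
\caption{The pairs $(u,\,G)$}\label{table:G}
\end{table}

\begin{proposition}\label{prop:min}
The minimum of $L_{38}$ is $6$.
\end{proposition}

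\begin{proof}
Suppose that $v\in M$ is non-zero and that $Q(v)\le6$.

If $(u,z)\ne(0,0)$, then at least six of the $x_w$ are non-zero.
Hence exactly six are non-zero, the corresponding $v_w$ are roots,
and the remaining two components, one of which is $v_*$, vanish.
Then (C3) contradicts Lemma~\ref{lem:key}.

If $u=z=0$ and $t_*\ne0$, then $Q(v_w)\equiv2$ for $w\in P_E$ by~\eqref{eq:QE6}. So $Q(v)\ge8$.

Finally, let $u=z=t_*=0$. Then $Q$ is divisible by $3$ on each component,
so at most two components are non-zero.
A non-zero solution of $\sum y_w=\sum\bar wy_w=0$ has at least three non-zero entries.
Hence all $y_w$ vanish, and the components of $v$ lie in $3D_4$, $3E_6\dual$ and $3A_2\dual$.
On the non-zero vectors of these lattices, $Q$ is at least $9$, $6$ and $3$, respectively.
There is only one summand $A_2$, so $v$ has a single non-zero component.
By (C3), its coordinate $s$ vanishes. Thus $v\in3N$, and $Q(v)\ge9$.
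\end{proof}

\section{Short vectors of $L_{38}$}\label{sec:short}
We sort the minimal vectors by their last component.

\begin{proposition}\label{prop:count}
Let $a\in A_2$. The number of $v\in M$ with $Q(v)=9$ and $v_*=a$ is
$$
399744,\quad 52947,\quad 540,\quad 1\qquad\textrm{for}\qquad Q(a)=0,\;1,\;3,\;9,
$$
respectively. It is zero for all other $a$.
\end{proposition}

Each of the values $1$, $3$ and $9$ is taken six times by $Q$ on $A_2$. Hence
$$
\tau(L_{38})=399744+6\,(52947+540+1)=720672,
$$
and Theorem~\ref{thm:main} follows.

\begin{proof}
Let $(t_*,s_*)$ be the coordinates of $a$, and put $m:=9-Q(a)$.
We must count the $v\in N'$ with $Q(v)=m$ that satisfy (C1), (C2) and (C3).
If $t_*\ne0$, then (C1) forces $Q(v)\ge6$, as in the proof of Proposition~\ref{prop:min}.
This excludes $Q(a)=4$ and $Q(a)=7$.
If $Q(a)=9$, then $a\in3A_2$, and $v=0$ is the only solution.
Up to the sign of $a$, three cases remain:
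$$
(m,t_*,s_*)=(9,0,0),\qquad(8,1,\textrm{arbitrary}),\qquad(6,0,1).
$$

\medskip
{\bf Step 1: the vectors with $u=z=0$.}
Let $m=8$. The components in $D_4$ vanish, and those in $E_6$ have $Q=2$.
By Lemma~\ref{lem:mult}(2), each choice of the $(y_w,s_w)$ for $w\in P_E$ gives one vector.
Conditions (C2) and (C3) leave $9^2\cdot3^3=2187$ choices.

Let $m=6$. All $y_w$ vanish, and $v$ is a minimal vector in one of the four copies of $3E_6\dual$,
with prescribed $s$. There are $4\cdot27=108$ such vectors.

Let $m=9$. If all $y_w$ vanish, then $v$ is three times a root, which gives $360$ vectors.
Otherwise exactly three $y_w$ are non-zero, and the corresponding components have $Q=3$.
Each triple of points supports $8$ solutions of (C2).
The numbers of triples with $0,1,2,3$ points in $P_E$ are $1,12,18,4$,
and the numbers of solutions of (C3) are then $1,1,3,9$.
By Lemma~\ref{lem:mult}(1), the total for $m=9$ is
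$$
360+8\cdot3^3\cdot(1+12+18\cdot3+4\cdot9)=22608.
$$

\medskip
{\bf Step 2: the other vectors, without condition (C3).}
Fix $(u,z)\ne(0,0)$. This determines all $x_w$ and $t_w$.
Let $S\subset P$ be the support of $(x_w)$. Either $S=P$, or $S=P\setminus\{j\}$ for one point $j$.
Let $\VVV$ be the set of $v\in N'$ with $Q(v)=m$ that satisfy (C1) and (C2) for this $(u,z)$.
For $w\in S$, write
$$
y_w=(\varepsilon_w+i\eta_w)x_w,\qquad s_w=t_w\varepsilon_w+\sigma_w
\qquad(\varepsilon_w,\eta_w,\sigma_w\in\F_3).
$$
Then $\eta_w=\nu(x_w)(Q(v_w)+t_w^2)$ by~\eqref{eq:QE6}.
Note that $Q(v_w)\le4$ for $w\in S$, and that $Q(v_j)\le3$.
By Lemmas~\ref{lem:root}(1) and~\ref{lem:mult},
the number of $v_w$ with given $Q(v_w)$, $\sigma_w$ and $\varepsilon_w$ does not depend on $\varepsilon_w$.

Fix $v_j$ (if $j$ exists) and the values $Q(v_w)$, with total $m$.
Then (C2) is a system of affine equations in $\varepsilon\in\F_3^S$ with linear part
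$$
\Phi(\varepsilon):=\Big(\sum_{w\in S}\varepsilon_wx_w,\;\sum_{w\in S}\varepsilon_w\bar wx_w\Big)\in\F_9^2.
$$
The linear forms that factor through $\Phi$ are
\begin{equation}\label{eq:forms}
\varepsilon\mapsto\sum_{w\in S}\varepsilon_w\re(\overline{x'_w}\,x_w),
\qquad\textrm{where}\quad x'_w=u'w+z'\quad(u',z'\in\F_9).
\end{equation}
Such a form vanishes if and only if $x'_w/x_w\in i\F_3$ on $S$.
A non-constant fractional linear function is injective, so this means that $(u',z')\in i\F_3\cdot(u,z)$.
Hence the image of $\Phi$ is the hyperplane of pairs $(Y,Y')$ with $\im(\bar zY+\bar uY')=0$.
The one compatibility condition of the system is thus the first equation of~\eqref{eq:iso},
and it holds because $m+t_*^2\equiv0$.
So the system has $3^{|S|-3}$ solutions.

It follows that $|\VVV|$ is $3^{|S|-3}$ times the coefficient of $q^{\,m-|S|}$
in a product of series, which we need only modulo $q^4$.
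By Lemma~\ref{lem:mult}, a point of $S\cap P_D$ or $S\cap P_E$ contributes the factor
$$
D(q):=1+q+3q^2+q^3\qquad\textrm{or}\qquad E(q):=1+3q+9q^2+13q^3,
$$
respectively.
The point $j$ contributes $1+24q^3$ if $j\in P_D$.
If $j\in P_E$, it contributes $1+72q^3$ when $t_j=0$, and $27q^2$ when $t_j\ne0$.
Table~\ref{table:types} lists the products, and the numbers of pairs $(u,z)$ of each type.
The sum of $|\VVV|$ over all $(u,z)\ne(0,0)$ is
\begin{equation}\label{eq:T0}
\begin{aligned}
81\cdot24\cdot138+27\,(24\cdot780+8\cdot592+24\cdot324)&=1111536&&(m=9),\\
81\cdot24\cdot15+27\,(24\cdot121+12\cdot93+20\cdot27)&=152280&&(m=8).
\end{aligned}
\end{equation}

\begin{table}[h]
$$
\begin{array}{cl|l|cc}
\multicolumn{2}{c|}{\textrm{type}} & \textrm{product} & t_*=0 & t_*=1\\
\hline
\mathrm{I} & S=P & 1+15q+138q^2+\cdots & 24 & 24\\
\mathrm{II} & j\in P_D & 1+14q+121q^2+780q^3+\cdots & 24 & 24\\
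\mathrm{III} & j\in P_E,\; t_j=0 & 1+12q+93q^2+592q^3+\cdots & 8 & 12\\
\mathrm{IV} & j\in P_E,\; t_j\ne0 & 27q^2+324q^3+\cdots & 24 & 20
\end{array}
$$
\caption{The $80$ non-zero pairs $(u,z)$}\label{table:types}
\end{table}

For $m=6$, only the $32$ pairs of types II and III occur, each with $|\VVV|=27$.
Lemma~\ref{lem:key} applies to them, and $G$ changes sign with $(u,z)$.
So (C3) holds for exactly half of these pairs.
With Step 1, the count for $m=6$ is $16\cdot27+108=540$.

\medskip
{\bf Step 3: condition (C3) for $m=8$ and $m=9$.}
Let $\omega$ be a primitive complex cube root of unity, and put
$$
T(u,z):=\sum_{v\in\VVV}\omega^{\,\sum s_w-\im z},\qquad T:=\sum_{(u,z)\ne(0,0)}T(u,z).
$$
The number of $v\in\VVV$ that satisfy (C3) is
$$
\big(\,|\VVV|+\omega^{s_*}T(u,z)+\omega^{-s_*}\overline{T(u,z)}\,\big)/3 .
$$
In $T(u,z)$, summation over $\sigma_w$ replaces the factor $E(q)$ by $1-5q^3$.
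Summation over $s_j$ replaces $1+72q^3$ by $1$, and $27q^2$ by $0$.
Summation over $\varepsilon$ gives zero unless $\sum_{w\in S}t_w\varepsilon_w$ is one of the forms~\eqref{eq:forms}.

Suppose that it is such a form.
The function $h(w):=\re(\overline{x'_w}\,x_w)$ on $\F_9$ is a linear combination of $1$, $\re w$, $\im w$ and $\nu(w)$.
It vanishes on $P_D$, so it is a multiple of $1+\im w$.
It equals $t_w$ on $S\cap P_E$, where $1+\im w$ takes both signs.
Hence $t_*=0$ and $h(w)=(1+\im w)\re z$.
In particular $T=0$ for $m=8$, and the count in that case is
$$
152280/3+2187=52947.
$$
Now let $m=9$. If $\re z\ne0$, the formula for $h$ shows that $uw+z$ has no zero in $\F_9\setminus P_D$.
So only the following three cases can contribute to $T$.

(a) Let $\re z=0$. Then all $t_w$ vanish.
For the types I, II and III, the relevant coefficients are those of
$q^2$ in $D^3$, of $q^3$ in $(1-5q^3)^4D^2(1+24q^3)$, and of $q^3$ in $(1-5q^3)^3D^3$.
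They are $12$, $12$ and $7$.
The eight pairs with $z=0$ are of type I.
For each of $z=\pm i$, there are $2$, $3$ and $4$ pairs of types I, II and III.
The contribution to $T$ is
$$
8\cdot81\cdot12-(2\cdot81\cdot12+3\cdot27\cdot12+4\cdot27\cdot7)=4104.
$$

In the other two cases we may take $\re z=1$, because $T(-u,-z)$ is the complex conjugate of $T(u,z)$.
We use the identity
$$
\sum_{w\in S}t_w\varepsilon_w=\re\sum_{w\in S}\overline{x'_w}\,y_w+\sum_{w\in S}\eta_w\im(\overline{x'_w}\,x_w).
$$
The first sum on the right is fixed by (C2), apart from the missing term at $j$.
For $w\in P_E$ only $Q(v_w)=1$ and $Q(v_w)=4$ survive, so $\eta_w$ is fixed too.

(b) Let $u=0$. We take $x'_w=(1-iw)/\bar z$, so that $\im(\overline{x'_w}\,x_w)=\re w$.
Up to a constant, the three points of $P_D$ contribute $D(q)D(\omega q)D(\omega^2q)$.
The whole product is then a series in $q^3$, and its coefficient of $q^2$ is zero.

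(c) Let $j\in P_D$. We take $x'_w=c$ as in~\eqref{eq:cx}.
The points $j\pm1$ contribute
$$
D(\omega q)D(\omega^2q)=1-q-2q^2-q^3+\cdots,
$$
and the point $j$ contributes $1+3q^3\sum_{y\ne0}\omega^{-\re(\bar cy)}=1-3q^3$.
The constant factor is $\omega^G$, with $G\ne0$ as in Lemma~\ref{lem:key}. Therefore
$$
T(u,z)=27\,\omega^G\,(-20-1-3).
$$
The nine pairs with $\re z=1$ and their negatives contribute $9\cdot27\cdot24=5832$.

Thus $T=4104+5832=9936$. By~\eqref{eq:T0} and Step 1, the count for $m=9$ is
$$
(1111536+2\cdot9936)/3+22608=399744 .
$$
This finishes the proof.
\end{proof}

\section{Lattices of rank $35$, $36$, $37$ and $39$}\label{sec:others}
We now prove Theorem~\ref{thm:others}.

\subsection{Sections}
Let $L_{37}$ and $L_{36}$ be the sublattices of $L_{38}$ defined by $v_*\in\Z a_0$ and by $v_*=0$.
They arise as in Section~\ref{subsec:code} from $N'\oplus\Z a_0$ and from $N'$.
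Counting as in Proposition~\ref{prop:iso}, we find that the codes have dimensions $18$ and $17$.
Since $\det(N')=2^6\cdot3^4$, formula~\eqref{eq:det} gives
$$
\det(L_{37})=2^7\cdot3^5,\qquad\det(L_{36})=2^6\cdot3^6.
$$
Both lattices have minimum $6$, and Proposition~\ref{prop:count} gives
$$
\tau(L_{37})=399744+2\cdot52947+2=505640.
$$

By Lemma~\ref{lem:mult}(2), there is a vector $g\in R_1\oplus R_{-1}$
whose two components have $Q=2$ and $x=y=0$, with $t_1=1$ and $t_{-1}=-1$.
Every $v\in M$ has $t_1=t_{-1}$, and hence $\intf{g,v}\equiv0$.
So $g$ belongs to $L_{36}\dual$, where its square-norm is $8/3$.
It is primitive there, because $L_{36}\dual\subset(N')\dual$ and $\min(E_6\dual)=4/3$.
Its orthogonal complement $L_{35}$ in $L_{36}$ therefore has determinant
$$
\tfrac83\det(L_{36})=2^9\cdot3^5.
$$
As $L_{35}$ contains $3R_w$ for $w\in P_D$, its minimum is $6$.

\subsection{An extension}
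We stack translates of $L_{38}$ in layers, as in the construction of laminated lattices~\cite[Chapter 6]{CS}.

\begin{lemma}\label{lem:hole}
There is a vector $p\in N\dual$ with $Q(p)\in1+3\Z$ such that, for every $v\in M$,
$$
\intf{p,v}\in3\Z,\qquad Q(p+v)\ge7,\qquad Q(2p+v)\ge3.
$$
\end{lemma}

\begin{proof}
The vector $f:=(a_1-a_2)/3\in A_2\dual$ has $Q(f)=1/3$,
and the inner product with $f$ reduces modulo $3$ to the coordinate $s$.
The vector $(0,2f)\in E_6\dual$ has the same property, with $Q=2/3$.
Let $e\in N\dual$ have these vectors as its components in $A_2$ and in the four copies of $E_6$,
and let its other components be zero.
Then $Q(e)=3$, and $\intf{e,v}\equiv s_*+\sum s_w$ for $v\in N$.
Choose $e'\in N$ whose coordinates $x$ and $t$ all vanish, and whose other coordinates satisfy
\begin{equation}\label{eq:syndrome}
\sum_wy_w=1,\qquad\sum_w\bar wy_w=0,
\end{equation}
and $s_*+\sum s_w=1$. Put $p:=e+e'$.
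Then $Q(p)\equiv\intf{e,e'}\equiv1$.
For $v\in M$ with parameters $(u,z)$, we have $\intf{p,v}\equiv\im z+\im\bar z=0$.
In particular $Q(p+v)\equiv1$.

The five components of $p+v$ in $E_6\dual$ and $A_2\dual$ lie outside $E_6$ and $A_2$,
so they contribute at least $3$ to $Q$. The same is true for $2p+v$.
It remains to exclude $Q(p+v)=4$.
If $(u,z)\ne(0,0)$, at least two components in $D_4$ are non-zero, and $Q(p+v)\ge5$.
Suppose that $u=z=0$ and $Q(p+v)=4$.
The coordinates $(x,y)$ are defined on $E_6\dual$ through the projection to $D_4\dual$.
For $p+v$, all $x_w$ vanish and the $y_w$ satisfy~\eqref{eq:syndrome}.
The components in $D_4$ have $Q\equiv0$, so they are zero.
At least three of the components in $E_6\dual$ have square-norm $4/3$.
The projection of such a component to $D_4\dual$ has square-norm $0$ or $1$,
and the second possibility would give $x_w\ne0$.
Hence at most one $y_w$ is non-zero.
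Since $0\notin P$, this contradicts~\eqref{eq:syndrome}.
\end{proof}

Take a new vector $b$ orthogonal to $N$ with $Q(b)=2$.
Let $L_{39}$ be $M+\Z(p+b)$ with the inner product divided by $3$.
For $v\in M$ and $k\in\Z$, we have
$$
Q\big(v+k(p+b)\big)=Q(v+kp)+2k^2\equiv k^2+2k^2\equiv0,
$$
so $L_{39}$ is even.
By Lemma~\ref{lem:hole}, this value is at least $9$, $11$ and $18$ for $|k|=1$, $|k|=2$ and $|k|\ge3$.
Hence $\min(L_{39})=6$, and
$$
\det(L_{39})=\tfrac43\det(L_{38})=2^8\cdot3^4.
$$
This completes the proof of Theorem~\ref{thm:others}.

\end{document}
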